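\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Top}{\mathsf T}
\newcommand{\cc}{\mathsf c}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\title{Critical corridors and eigenvector dimension\\ in the Anderson model on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
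\begin{document}
\maketitle

\begin{abstract}
We determine the finite-size scaling of eigenvectors across the Anderson
transition on a random regular graph with $N$ vertices and any fixed degree
$K+1\ge3$. Let $\lambda$ be the Abou-Chacra--Anderson--Thouless eigenvalue and
$\sigma^2$ its logarithmic curvature. Put
$\log N_\xi=\pi\sigma/\sqrt{2\log(K\lambda)}$ when $K\lambda>1$, and
$N_\xi=\infty$ otherwise. We prove that a typical eigenvector is spread over
$\max\{1,N/N_\xi\}N^{o(1)}$ vertices, also when the energy and the disorder
vary with $N$. This confirms, at the level of exponents, the crossover
predicted by Fyodorov and Mirlin and by Tikhonov, Mirlin and Skvortsov.
Eigenvectors have dimension zero at the mobility edge, and keep it until
$\log(K\lambda)$ reaches $\pi^2\sigma^2/(2\log^2N)$. The hypotheses cover
Gaussian and Cauchy disorder at every energy, and uniform disorder in an
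explicit energy range. For Cauchy disorder at the band center we also prove
that the correlation-length exponent is $1/2$. The proof tests a cavity
recursion against corridor profiles of width comparable to $\log N$. Level
statistics in the critical window remain open.
\end{abstract}

\noindent\textbf{Keywords:} Anderson transition; random regular graph;
finite-size scaling; corridor; cavity method.\\
\textbf{MSC:} 82B44; 60B20; 60J80.

\section{Introduction}
The Anderson model adds independent random potentials to the adjacency
matrix of a graph. The squared entries of a normalized eigenvector form a
probability distribution on the $N$ vertices. The eigenvector has
\emph{dimension} $D$ if almost all of this distribution sits on entries of
size $N^{-D+o(1)}$. Localization corresponds to $D=0$ and full
delocalization to $D=1$.

A random regular graph resembles the infinite regular tree near almost every
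vertex, and the two models are expected to have the same mobility edge. The
question studied here is how $D$ passes from zero to one when the parameters
approach that edge as $N$ grows. The physics prediction
\cite{FM,TMS,TM} involves a \emph{correlation volume} $N_\xi$, whose
logarithm diverges like the inverse square root of the distance to the edge.
A graph with $N\ll N_\xi$ should look localized, even on the delocalized
side. For $N\gg N_\xi$, an eigenvector should occupy $N/N_\xi$ vertices. We
prove both statements up to factors $N^{o(1)}$.

Convergence to the tree does not decide this question. The paths that matter
have length at least of order $\log^2N$, whereas the diameter of the graph
has order $\log N$. The tree recursion has to be established inside the
finite graph, close to the scale of the level spacing, and with errors that
remain small on events of polynomially small probability.

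\subsection{Two calculations behind the answer}
On the tree with $K$ children per vertex, the diagonal resolvent entries at
$z=E+i\eta$ obey
\[
 \Gamma=-\frac1{z-V+\Gamma_1+\dots+\Gamma_K},\qquad
 \im\Gamma=|\Gamma|^2\Bigl(\eta+\sum_i\im\Gamma_i\Bigr).
\]
While the imaginary parts are small, the logarithms of their contributions
move like a branching random walk with increments $\log|\Gamma|^2$. Tilting
by the square root gives a centered walk with variance $\sigma^2$ and a
growth factor $K\lambda$ per generation. Contributions saturate at size one,
and they stop mattering below the typical size $e^{-L}$. The walk is thus
confined to a corridor of width $L$, at a cost $\pi^2\sigma^2/(2L^2)$ per
step. Growth and cost balance when $L$ equals
\[
 \ell=\frac{\pi\sigma}{\sqrt{2\log(K\lambda)}}.
\]
This suggests that $\im\Gamma$ is typically about $\max\{\eta,e^{-\ell}\}$.

Next write the resolvent at a vertex as $1/(V-x-iS)$, where $x$ and $S$ do
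not depend on the potential $V$ there. The mean of its imaginary part comes
from the event $|V-x|\lesssim S$. Hence a fraction $S$ of the vertices
carries the eigenvectors with eigenvalues within $\eta$ of $E$. For $\eta$
near $1/N$, these are about $\max\{1,Ne^{-\ell}\}$ vertices. Both
calculations are heuristic. The proofs supply the missing estimates.

\subsection{Earlier work and what is added}
The threshold $K\lambda=1$ is due to Abou-Chacra, Anderson and Thouless
\cite{AAT}. The divergence of $N_\xi$ was derived by supersymmetric methods
\cite{Zirnbauer,MF}, and Fyodorov and Mirlin \cite{FM} applied these methods
to eigenvectors of sparse random matrices. Tikhonov, Mirlin and Skvortsov
\cite{TMS} described the crossover at $N\approx N_\xi$ on random regular
graphs; see also \cite{GM}. The use of a complex exponent to compute
$\log N_\xi$ appears in \cite{TM}, and a traveling-wave interpretation in
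\cite{MG}. These arguments are not rigorous, and a correlation-length
exponent $1$ has been proposed in place of $1/2$ \cite{KAI,SLS}. The review
\cite{PVT} describes the debate.

On the tree, Aizenman and Warzel \cite{AW} proved a criterion for absolutely
continuous spectrum. Bapst \cite{Bapst} and Aggarwal and Lopatto \cite{AL}
analyzed the transfer operator at large degree, and \cite{AL} establishes
mobility edges in that regime. The closest result on finite graphs is that of
Liu and Lopatto \cite{LL}, who obtain a mobility edge on random regular
graphs of large degree. At weak disorder, quantum ergodicity is proved in
\cite{AS} and eigenvalue universality in the preprint \cite{OAI}. These works
do not treat the critical window. Our theorem holds for every degree and
covers both phases, the edge itself, and parameters that approach the edge at
any rate.

The strategy is adapted from Skiredj and Berrada \cite{SB}, who study
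occupation of levels by a ray of a branching random walk. They confine the
tilted walk to a corridor, balance the cost of a ground-state profile against
the number of descendants, and control the correction through pairs of
siblings. We follow this scheme but use none of their theorems. Corridor
arguments themselves are older \cite{FZ,Jaffuel}, and shifts of order
$\log^{-2}N$ occur in \cite{BD,DSW}.

A finite graph lacks the fresh descendant trees used in \cite{SB}. Our main
technical contribution is a substitute for them, namely
Lemma~\ref{incoherence} and Proposition~\ref{recursion}. Several ingredients
have antecedents. Local resampling of regular graphs is used in \cite{BHY},
and comparison of consecutive system sizes in \cite{ASS}. Tuning one
potential to a resonance, and improving a lower tail by branching, follow
ideas of \cite{AW}. The kernel $T$ below is the transmission coefficient of
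Miller and Derrida \cite{MD}. Section~\ref{real} uses the contraction
argument of Earle and Hamilton \cite{EH}.

The results and an outline of the proof are in Section~\ref{model}.

\section{Model and main results}\label{model}
Fix $d\ge3$ and put $K=d-1$. For $dN$ even, let $\mathsf A$ be the adjacency
matrix of a uniform simple $d$-regular graph on $N$ vertices. Let
$H=\mathsf A+V$, where the potentials $V(x)$ are independent with density
$\rho$. Write $E_j$ for the eigenvalues, $\varphi_j$ for real orthonormal
eigenvectors, and $G=(H-z)^{-1}$. Put $\br x=(1+x^2)^{1/2}$.

The density $\rho$ and a reference energy $E$ may depend on $N$. We assume,
for a fixed $A\ge1$, that $|E|\le A$, that $\rho$ has total variation at most
$A$, and that
\begin{equation}\label{H}
 \rho(v)\le A\br v^{-2}\quad(v\in\R),\qquad
 \rho(v)\ge1/A\quad\text{if }|v-E|\le2d\|\rho\|_\infty+1/A .
\end{equation}
Gaussian and Cauchy densities qualify at every energy and every positive
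disorder strength. The uniform density on $[-\gamma/2,\gamma/2]$ qualifies
when $|E|<\gamma/2-2d/\gamma$. This includes the standard numerical setting
$d=3$, $E=0$, in which the transition is found at $\gamma\simeq18.17$
\cite{TM}.

Constants $c,C>0$ may depend on $d$, on $A$, and on the exponent $a$ below.
Any further dependence is indicated.

\subsection{The threshold and the correlation volume}
\begin{proposition}[The real recursion and its transfer operator]\label{transfer}
The equation in law
\begin{equation}\label{RDE}
 X=-1/(E-V+X_1+\dots+X_K),
\end{equation}
with independent variables on the right and $X_i$ distributed as $X$, has
exactly one real solution $\nu$. Let $p$ be the density of
$E-V+X_1+\dots+X_{K-1}$. For $\beta$ near $1/2$, let
\[
 \Lop_\beta f(y)=|y|^{2\beta-2}\int p(x+1/y)f(x)\,dx
\]
act on the functions for which $\br x^{2-2\beta}f(x)$ is continuous on
$\R\cup\{\infty\}$. This operator has a simple dominant eigenvalue
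$\lambda(\beta)$, which is analytic and satisfies
\[
 \lambda(\beta)=\lambda(1-\beta),\qquad
 c\le\sigma^2:=(\log\lambda)''(1/2)\le C .
\]
\end{proposition}

Write $\lambda=\lambda(1/2)$, and define $\ell=\log N_\xi$ by
\[
 \ell=\frac{\pi\sigma}{\sqrt{2\log(K\lambda)}}\quad\text{if }K\lambda>1,
 \qquad \ell=\infty\quad\text{if }K\lambda\le1 .
\]
We assume that
\begin{equation}\label{alpha}
 \ell/\log N\longrightarrow\alpha\in[0,\infty],
\end{equation}
which can always be arranged by passing to a subsequence.

\subsection{Eigenvectors across the transition}
\begin{theorem}[Eigenvector dimension]\label{main}
Assume \eqref{H} and \eqref{alpha}, and put $D=\max\{0,1-\alpha\}$. Fix
$\tau\in(0,1)$ and let $I=[E-N^{-\tau},E+N^{-\tau}]$. The expected number of
eigenvalues in $I$ is of order $N|I|$, and for every $\eps>0$,
\[
 \E\sum_{j:E_j\in I}\ \sum_x\varphi_j(x)^2\,
 \ind\bigl\{\varphi_j(x)^2\notin[N^{-D-\eps},N^{-D+\eps}]\bigr\}=o(N|I|).
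\]
\end{theorem}

In particular, the entropy $-\sum_x\varphi_j(x)^2\log\varphi_j(x)^2$ equals
$(D+o(1))\log N$ for all but an expected number $o(N|I|)$ of these
eigenvectors. The theorem is deduced from a resolvent estimate that holds on
every polynomial scale above the level spacing.

\begin{theorem}[Typical local density of states]\label{ldos}
Assume \eqref{H} and \eqref{alpha}. For $a\in(0,1)$, $z=E+iN^{-a}$, and a
fixed vertex $o$,
\[
 \frac{\log\im G(o,o)}{\log N}\longrightarrow-\min\{a,\alpha\}
 \quad\text{in probability}.
\]
\end{theorem}

The table lists the regimes in terms of the limit $t$ of
$2\log(K\lambda)\log^2N/(\pi^2\sigma^2)$.
\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
Regime & Location & Dimension\\
\midrule
$t\le0$ & localized phase and mobility edge & $0$\\
$0<t\le1$ & delocalized side, below the crossover & $0$\\
$1<t<\infty$ & critical window, above the crossover & $1-t^{-1/2}$\\
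$t=\infty$ & remainder of the delocalized phase & $1$\\
\bottomrule
\end{tabular}
\end{center}

To express the window through the disorder strength, one needs the order to
which $\log(K\lambda)$ vanishes. We determine it in one case.

\begin{corollary}[The exponent $1/2$]\label{cauchy}
Let $\rho$ be the centered Cauchy density with scale $\gamma$, and let $E=0$.
There is a unique $\gamma_c>0$ at which $K\lambda=1$. There is also a constant
$x_c>0$ such that, for $x\in\R$ and $\gamma=\gamma_c-x/\log^2N$,
Theorem~\ref{main} holds with
\[
 D=0\quad(x\le x_c),\qquad D=1-\sqrt{x_c/x}\quad(x>x_c).
\]
\end{corollary}

\subsection{Guide to the proof}
\paragraph{From many children to one walk.}
A point of the upper half-plane can be regarded as a Cauchy law. For suitable
test functions, the recursion is then bounded by $K$ copies of a chain in
which one child is complex and its siblings are real. The loss in this bound
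is a sum over pairs of siblings. Corridor profiles provide a test function
that contracts when $L<\ell$ and one that expands when $L>\ell$.

\paragraph{Why loops can be ignored.}
We leave some half-edges unpaired and call them ports. The tree recursion is
accurate if the resolvent entry between two ports is much smaller than the
geometric mean of their imaginary parts. If this failed, a resonance at one
added vertex would give that vertex more than its share of the Ward identity.

\paragraph{Why rare events cause no loss.}
The test functions have polynomially small means, so errors must be measured
against a weight. Surgery at a random place cannot appreciably lower the mean
of the weight. We pass to an ensemble where surgery cannot appreciably raise
it either. In that ensemble, exceptional events carry almost no weight.

\paragraph{Why concentration is unnecessary.}
For the lower bound we suppose that nearly all ports have imaginary part well
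below $e^{-\ell}$. Our weight selects such samples. The sibling correction is
then small, and the expanding profile gives a contradiction.

\section{The real recursion forgets its leaves}\label{real}
For $\zeta$ in the upper half-plane $\HH$, let
$\cc_\zeta(x)=\im\zeta/(\pi|x-\zeta|^2)$. We use the classical rules
\begin{equation}\label{rules}
 \cc_\zeta*\cc_{\zeta'}=\cc_{\zeta+\zeta'},\qquad
 X\sim\cc_\zeta\ \Longrightarrow\ -1/X\sim\cc_{-1/\zeta}.
\end{equation}
Bounded variation gives $\|\rho*\cc_{i\eta}-\rho\|_1\le C\sqrt\eta$. Put
$t_0=2\|\rho\|_\infty+1/(2dA)$.

\begin{lemma}[Loss of memory]\label{mixing}
Equation \eqref{RDE} has a unique solution $\nu$, with density comparable to
$\br x^{-2}$. Run \eqref{RDE} on a tree of depth $n$ from arbitrary
independent real leaf variables. The law at the root is then within
$Ce^{-cn}$ of $\nu$ in total variation.
\end{lemma}
\begin{proof}
One level above the leaves, $X$ has density at most $\|\rho\|_\infty x^{-2}$.
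Thus $\PP(|X|>t)\le2\|\rho\|_\infty/t$ and $\PP(|X|\le t_0)\ge c$. At the
second level, the denominator in \eqref{RDE} has density at most
$C\br x^{-2}$, and at least $c$ on $[-1/(2A),1/(2A)]$. So $X$ has density at
most $C\br x^{-2}$, and at least $cx^{-2}$ for $|x|\ge2A$. A sum of two such
variables has density at least $c\br x^{-2}$ everywhere. From the third level
on, all densities therefore lie between $c\br x^{-2}$ and $C\br x^{-2}$.

Call a family of laws $(\mu_t)_{|t|<1}$, with $t$ complex,
\emph{holomorphic} if $\int e^{isx}\mu_t(dx)$ is holomorphic in $t$ for every
$s\ge0$. Its characteristic function is harmonic in $t$, so the Poisson
formula holds for the measures themselves. Hence $\int h\,d\mu_t$ is harmonic
for bounded Borel $h$, and $\mu_t$ is locally Lipschitz in total variation.
By Laplace transformation and Morera's theorem, a family continuous in total
variation is holomorphic exactly when $\int(x+w)^{-1}\mu_t(dx)$ is
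holomorphic for every $w\in\HH$. The definition shows that convolution
preserves holomorphic families. The identity
$(w-1/x)^{-1}=w^{-1}+w^{-2}(x-1/w)^{-1}$ shows the same for inversion. So the
recursion preserves them.

Let $a_n$ be the supremum of the gradient at $t=0$ of $\E h(X)$, where $X$ is
the root variable at depth $n$, $h$ is real with $|h|\le1$, and each leaf
carries a holomorphic family. Then $a_n\le2$. In a tree of depth $n+3$,
replace every family three levels above the leaves by
$\mu_0+(1+\delta)(\mu_t-\mu_0)$. For a fixed small $\delta$, the density
bounds show that these are again holomorphic families of laws. The root law
is multilinear in them, so the gradient is multiplied by $1+\delta$. Therefore
$a_{n+3}\le a_n/(1+\delta)$.

Suppose the leaves have laws $\cc_{\zeta_u}$. There is a holomorphic map from
the disc to $\HH^{K^n}$ that takes the values $(i)_u$ and $(\zeta_u)_u$ at two
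points of hyperbolic distance $\max_u\dist(i,\zeta_u)$. Apply the gradient
bound along the geodesic between them, using automorphisms of the disc. The
two root laws differ by at most $Ce^{-cn}\max_u\dist(i,\zeta_u)$.

For arbitrary leaves, condition on the values $x_u$ one level above them. All
satisfy $|x_u|\le K^{4n}$, except with probability $CK^{-3n}$. Replacing each
$x_u$ by the law $\cc_{x_u+iK^{-4n}}$ costs $CK^{-n}$ in total variation, and
the resulting distances to $i$ are $O(n)$. Thus any two root laws at depth $n$
differ by at most $Ce^{-cn}$. This gives existence, uniqueness, and the rate.
\end{proof}

Changing the law of $E-V$ by $\delta$ in total variation changes a root law at
depth $n$ by at most $K^n\delta$. Optimizing $n$ shows that $\nu$ is H\"older
continuous in $E$.

\section{Corridor profiles in the hyperbolic plane}\label{corridor}
\subsection{The transfer operator}
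\begin{proof}[Proof of Proposition~\ref{transfer}]
By Lemma~\ref{mixing}, $p$ belongs to the set $\mathcal P$ of $C$-Lipschitz
densities between $c\br u^{-2}$ and $C\br u^{-2}$. This set is compact for
the norm $\|p\|_*=\sup\br u^{3/2}|p(u)|$. On $g=\br x^{2-2\beta}f$ the
operator becomes
\[
 g\longmapsto\br{1/y}^{2-2\beta}\int p(x+1/y)\br x^{2\beta-2}g(x)\,dx .
\]
For $|\beta-1/2|<1/8$, it is bounded on $C(\R\cup\{\infty\})$ by $C\|p\|_*$,
linear in $p$, and analytic in $\beta$. To see this, split the integral at
$|x|=1/(2|y|)$; the limit at $y=0$ is $g(\infty)\int p$.

Let $\beta=1/2$ and $p\in\mathcal P$. Splitting at $|t|=1$ gives
\[
 \int p(t+s)\,p(x+1/t)\frac{dt}{|t|}
 \asymp\br s^{-1}\br x^{-2}+\br s^{-2}\br x^{-1}.
\]
With respect to $\cc_i(x)\,dx$, the square of the operator thus has kernel
comparable to $\br x^{-1}+\br{1/y}^{-1}$, and its fourth power has kernel
comparable to one. A positive operator with such a power has a simple dominant
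eigenvalue, a spectral gap, and a strictly positive eigenfunction
\cite{Birkhoff}. Analytic perturbation of a simple isolated eigenvalue
\cite{Kato} extends the eigenvalue and the eigenfunction
$f_\beta=\br x^{2\beta-2}g_\beta$ to a neighborhood of
$\mathcal P\times\{1/2\}$. We normalize by $\int g_\beta\cc_i=1$. All bounds
are uniform by compactness.

Put $Qf(y)=\int p(x+y)f(x)\,dx$. The substitution $y\mapsto1/y$ gives
\[
 \int Qf_{1-\beta}\cdot\Lop_\beta f_\beta
 =\int\Lop_{1-\beta}f_{1-\beta}\cdot Qf_\beta .
\]
Since $Q$ is symmetric and $\int f_{1-\beta}Qf_\beta\ne0$ near $1/2$, we get
$\lambda(\beta)=\lambda(1-\beta)$. This holds for every real $p$ in the
neighborhood. In particular, $\lambda(1/2+i\theta)$ is real.

For real $\beta$, the function
$\pi_\beta(y,x)=|y|^{2\beta-2}p(x+1/y)f_\beta(x)/(\lambda(\beta)f_\beta(y))$
is a positive Markov kernel. At $\beta=1/2$, its invariant density is
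proportional to $f_\beta Qf_\beta$. Differentiate $\int\pi_\beta(y,x)\,dx=1$
twice and integrate against that density. The bounded terms
$\partial_\beta^2\log f_\beta$ cancel, so $\sigma^2$ is the stationary mean of
$(\partial_\beta\log\pi_\beta)^2$. This mean is positive, because
$\partial_\beta\log f_\beta(x)=2\log\br x+O(1)$ is not constant. Compactness
makes the lower bound uniform.
\end{proof}

On $\mathcal P$, the distance $\|p-p'\|_*$ is at most $C\|p-p'\|_1^{1/8}$.
Hence $\lambda$ and $\sigma$ are H\"older continuous in $E$. The limit
\eqref{alpha} is therefore the same for all energies in the interval $I$ of
Theorem~\ref{main}.

\subsection{Test functions and sibling pairs}
Let $r(\zeta)=\dist(i,\zeta)$ in the hyperbolic metric. Then
\[
 r(-1/\zeta)=r(\zeta),\qquad
 2\cosh r(\zeta)=\frac{1+|\zeta|^2}{\im\zeta},\qquad
 e^{-r(\zeta)}\le\min\{1,\im\zeta\}.
\]
Call a positive function on $\HH^s$ a \emph{Harnack function} if its logarithm
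is $1$-Lipschitz in each variable. Positive harmonic functions are examples.
The class is closed under positive mixtures and, by the Schwarz--Pick lemma,
under substitution of $-1/(z-V+\zeta_1'+\dots+\zeta_K')$ for one variable.
For nonzero $\psi\ge0$ put
\[
 T(\zeta,w)=\frac{4\im\zeta\,\im w}{|\zeta-\bar w|^2}
 =\cosh^{-2}\frac{\dist(\zeta,w)}2,\qquad
 \Top\psi(\zeta)=\int T(\zeta,w)\psi(w)\,d\mathrm{vol}(w),
\]
where $\mathrm{vol}$ is hyperbolic area. The operator $\Top$ commutes with
isometries, and $\Top\psi$ is a Harnack function whenever it is finite. Direct
integration gives $\Top(\im w)^\beta=C_\beta(\im\zeta)^\beta$ for
$0<\beta<1$. Rotating $\zeta$ about $i$ to the point $ie^{-r(\zeta)}$, we
obtain
\begin{equation}\label{Tbound}
 \Top e^{-\beta r}\le C_\beta e^{-\beta r}.
\end{equation}
For $b>0$ write $y_b(\zeta)=\im\zeta/(\im\zeta+b)$.

\begin{lemma}[Sibling inequality]\label{sibling}
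Let $\Psi=\Top\psi$ and $\Delta=\zeta_0+\dots+\zeta_K$, with all
$\zeta_j\in\HH$. Put $J_j=\int\Psi(\zeta_j+u)\cc_{\Delta-\zeta_j}(u)\,du$.
Then $\Psi(\Delta)\le\sum_{j=0}^KJ_j$. If $\psi$ is supported in
$\{\im w\ge b\}$, then also
\[
 \Psi(\Delta)\ge\sum_{j=1}^K
 \Bigl(1-\sum_{1\le l\le K,\ l\ne j}y_b(\zeta_l)\Bigr)_+J_j .
\]
\end{lemma}
\begin{proof}
Since $y_b$ decreases in $b$, it suffices to treat $\Psi=T(\cdot,x+ib)$. In
that case $\Psi(\zeta)=4\pi b\,y_b(\zeta)\cc_{\zeta+ib}(x)$, and \eqref{rules}
gives $J_j=4\pi b\,y_b(\zeta_j)\cc_{\Delta+ib}(x)$. The upper bound is now the
subadditivity of $y_b$. For the lower bound, put $Y_j=\im\zeta_j$ and
$S=Y_1+\dots+Y_K$. Then $y_b(\Delta)\ge\sum_{j\ge1}Y_j/(S+b)$, and
\[
 \frac{Y_j}{S+b}=y_b(\zeta_j)\Bigl(1-\sum_{l\ne j}\frac{Y_l}{S+b}\Bigr)
 \ge y_b(\zeta_j)\Bigl(1-\sum_{l\ne j}y_b(\zeta_l)\Bigr)_+ .\qedhere
\]
\end{proof}

For $1\le M\le\infty$ define
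$P_Mf(\zeta)=\int_{|u|\le M}f(u-1/\zeta)p(u)\,du$. This operator commutes with
$\Top$.

\begin{lemma}[Contracting and expanding profiles]\label{profile}
Fix $\eps\in(0,1/10)$ and let $L$ be large. In each case below there is
$\Psi=\Top\psi$ with the stated property, with constants that may depend on
$\eps$.
\begin{enumerate}
\item[(i)] If $L\le(1-\eps)\ell$, then
$KP_\infty\Psi\le(1-cL^{-2})\Psi+e^{-(1/2-3\eps)L}$.
\item[(ii)] If $L\ge(1+\eps)\ell$ and $M=L^{10}$, then
$KP_M\Psi\ge(1+cL^{-2})\Psi$, and $\psi$ is supported in
$\{r\le(1+\eps)L\}$.
\end{enumerate}
In both cases
\begin{equation}\label{size}
 c\min\{e^{-r/2},e^{(1/2-\eps)L-r}\}\le\Psi\le CLe^{-r/2},\qquad
 e^{-r/2}\le C\Psi+e^{-(1/2-\eps)L}.
\end{equation}
\end{lemma}
\begin{proof}
Take $M=\infty$ in case (i). Put $\theta=\pi/L$ and $\beta=1/2+i\theta$. Let
$\lambda_M$ and $f_\beta$ be the eigenvalue and eigenfunction for
$p\ind_{[-M,M]}$. Truncation changes $p$ by $O(L^{-5})$ in $\|\cdot\|_*$, so
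\begin{equation}\label{cost}
 \log(K\lambda_M)=\log(K\lambda)-\frac{\pi^2\sigma^2}{2L^2}+O(L^{-4}).
\end{equation}
Define
\[
 \Phi(w)=\frac1\pi\re\int\Bigl(\frac{\im w}{|w-x|^2}\Bigr)^{\beta}f_\beta(x)\,dx .
\]
The kernel $\im w/|w-x|^2$ at $(u-1/w,x)$ is $y^2$ times its value at $(w,y)$,
where $y=1/(u-x)$. Changing variables from $u$ to $y$ gives
$P_M\Phi=\lambda_M\Phi$.

Let $t$ be the boundary angle seen from $i$, measured from the endpoint $x_w$
of the ray from $i$ through $w$. Then
\[
 \Phi(w)=\re\int_{-\pi}^{\pi}
 \bigl(e^{-r}+2\sinh r\,\sin^2(t/2)\bigr)^{-\beta}g_\beta\,\frac{dt}{2\pi}.
\]
In particular $|\Phi|\le C(1+r)e^{-r/2}$. For $e^{-r}\ll|t|\ll1$, the
expression in parentheses is asymptotic to $e^rt^2/4$. The functions
$g_{1/2}$, for $p\in\mathcal P$, are equicontinuous and bounded away from
zero, and $g_\beta$ converges uniformly to them. Substituting $|t|=e^{-s}$
gives, as $r,L\to\infty$,
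\[
 e^{r/2}\Phi(w)=\frac2\pi g_{1/2}(x_w)\frac{\sin(\theta r)}\theta+o(r).
\]
For bounded $r$, the function $\Phi$ is bounded below when $L$ is large. Hence
\[
 \Phi\ge ce^{-r/2}\quad\text{for }r\le(1-\eps)L,\qquad
 \Phi<0\quad\text{for }(1+\eps)L\le r\le3L/2 .
\]

In case (ii), take $\psi=\Phi_+\ind_{\{r\le(1+\eps)L\}}$. It dominates $\Phi$
on $\{r\le3L/2\}$, and one step of $P_M$ changes $r$ by $O(\log L)$. Thus
$P_M\psi\ge\lambda_M\psi$. Apply $\Top$ and \eqref{cost}.

In case (i), take $\psi=\Phi\ind_{\{r\le R\}}$ with $R=(1-2\eps)L$. By
$p\le C\cc_i$ and \eqref{rules}, we have $P_\infty e^{-r}\le Ce^{-r}$.
Jensen's inequality gives the same bound for $e^{-r/2}$ and $e^{-r/4}$. Since
$\psi\le\Phi+CLe^{-(1-\eps)L/4}e^{-r/4}$, it follows that
\[
 P_\infty\psi\le(\lambda_M+CLe^{-\eps L/4})\psi\quad\text{on }\{r\le R\}.
\]
On $\{r>R\}$ we have
$P_\infty\psi\le CLe^{-r/2}\le CLe^{-(1/2-\eps)R}e^{-\eps r}$. Apply $\Top$,
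\eqref{Tbound}, and \eqref{cost}.

The upper bound in \eqref{size} follows from \eqref{Tbound}. For the lower
bound, integrate over a unit ball in $\{r\le(1-2\eps)L\}$ as close as possible
to the given point. The last inequality is a consequence of the lower bound.
\end{proof}

\section{Ports and surgery at a random place}\label{ports}
Fix $a\in(0,1)$ and put
\[
 \eta=N^{-a},\qquad z=E+i\eta,\qquad \Lambda=(N\eta)^{1/1000}.
\]
In the ensemble $\G(n,m)$, each of $n$ vertices has $d$ half-edges. A uniform
ordered list of $m$ distinct half-edges is left unpaired; these are the
\emph{ports}. The remaining half-edges are paired uniformly, and the
potentials are independent with density $\rho$. The ports are exchangeable. If
port $i$ belongs to the vertex $x_i$, write
\[
 G_{ij}=G(x_i,x_j),\qquad \Gamma_i=G_{ii},\qquad Y_i=\im\Gamma_i .
\]

We use the following standard facts \cite{AWbook}. The matrix $\im G$ is
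positive semidefinite, and the Ward identity reads
$\sum_y|G(x,y)|^2=\im G(x,x)/\eta$. Conditionally on the graph and on all
potentials except those at $x$ and $y$,
\begin{equation}\label{weak}
 \PP(|G(x,y)|>t)\le C/t .
\end{equation}
For $x=y$ the constant is $2\|\rho\|_\infty$, and the conditional mean of
$\im G(x,x)$ is at most $\pi\|\rho\|_\infty$. The Ward identity and
$\|G\delta_x\|\,\|(H-\bar z)\delta_x\|\ge1$ give
\begin{equation}\label{floor}
 Y_i\ge c\eta\br{V(x_i)}^{-2}.
\end{equation}
Adding $v\in\R$ to $V(x_j)$ leaves $|G_{ij}|^2/Y_j$ unchanged, and the new
values satisfy
\begin{equation}\label{rankone}
 |\Gamma_i'-\Gamma_i|=|G_{ij}|^2\,|v-v^2\Gamma_j'|\le|G_{ij}|^2/Y_j .
\end{equation}
If a new vertex $o$ with potential $V$ is joined to a set $J$ of ports, put
$\Delta=z-V+\sum_{j,l\in J}G_{jl}$ and $g_i=\sum_{j\in J}G_{ij}$. The Schur
complement formula gives the new resolvent:
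\begin{equation}\label{schur}
 G^+(o,o)=-1/\Delta,\qquad G^+(x_i,o)=g_i/\Delta,\qquad
 \Gamma_i^+=\Gamma_i-g_i^2/\Delta .
\end{equation}

We use $|J|=d$ or $|J|=K$. In the second case the remaining half-edge of $o$
becomes a port. Up to relabeling, the result is $\G(n+1,m-d)$ or
$\G(n+1,m-K+1)$, conditioned on $o$ having no loop and no further port. That
condition has probability $1-O(m/n)$.

A \emph{surgery} cuts $d$ uniformly chosen oriented edges, appends the $2d$
freed half-edges to the list of ports, and resamples the potentials at their
vertices. It may then join a new vertex to $K$ or to $d$ of these new ports.
Each ensemble thus has three \emph{successors}. Without the new vertex, the
result is exactly $\G(n,m+2d)$.

\begin{lemma}[Surgery preserves the old ports]\label{surgery}
Let $N-1\le n\le2N$ and $m\le\Lambda^2$. For all old configurations outside a
set of probability $e^{-\sqrt N}$, the following holds with conditional
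probability at least $1-C\Lambda^{-10}$. For all old ports $i,j$ and all new
ports $l$,
\[
 |G'_{ij}-G_{ij}|\le\Lambda^{-800}\sqrt{Y_iY_j},\qquad
 |G'_{il}|^2\le\Lambda^{-800}Y_i',\qquad |V'(x_l)|\le\Lambda^{10}.
\]
\end{lemma}
\begin{proof}
By Chernoff's bound, we may assume that the proportion of old vertices with
$|V|>\Lambda^{10}$ is at most $C\Lambda^{-10}$. Regard the new vertex, if
there is one, as an isolated vertex of the old graph. Let $B$ be the set of
affected vertices. A given old vertex belongs to $B$ with probability at most
$C/N$. The Ward identity and Markov's inequality give
$|G(x_i,y)|^2\le\Lambda^{-900}Y_i$ for all $i$ and all $y\in B$, except with
probability $C\Lambda^{-98}$. Outside a further event of probability
$C\Lambda^{-10}$, the old and new potentials on $B$ and, by \eqref{weak}, the
entries of $G'$ on $B\times B$ have modulus at most $\Lambda^{10}$. The
difference $U=H'-H$ is supported on $B\times B$ and has norm at most
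$C\Lambda^{10}$. Now use $G'=G-GUG'=G-GUG+GUG'UG$.
\end{proof}

Call an ensemble \emph{reachable} if it has at most $\Lambda^2$ ports and is
obtained from $\G(N-1,d)$ by successive surgeries. Every surgery adds ports,
so fewer than $\Lambda^2$ are involved. Summing the errors, we can couple a
reachable ensemble with $\G(N-1,d)$ so that, with probability $1-o(1)$,
\begin{equation}\label{transferback}
 |G'_{ij}-G_{ij}|=o(1)\sqrt{Y_iY_j}\qquad(i,j\le d).
\end{equation}

Given $b>0$ and $0\le k\le(\log N)^{30}$, define in every ensemble
\[
 \Theta(\zeta)=\min\{1,\eta+\im\zeta\}^{1/2},\qquad
 q=\frac1m\sum_{i=1}^my_b(\Gamma_i),\qquad W=e^{-kq},\qquad
 F=\Theta(\Gamma_1)W .
\]
Both $\Theta$ and $y_b$ are Harnack functions. We will repeatedly use the
following consequence. If all but a proportion $N^{-c}$ of the ports persist
and move by hyperbolic distance at most $N^{-c}$, then $W$ changes by a factor
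$1+O(N^{-c/2})$.

In the ensemble selected by the next lemma, put $\M=\E F+N^{-3/4}$. A number
is \emph{negligible} if it is $O(N^{-c}\M)$. An event $\mathcal E$ is
negligible if $\E[F;\mathcal E]$ is. The exponent $c$ never depends on $b$ or
$k$. Errors of size $O(m/N)$ from the conditioning above are negligible.

\begin{lemma}[A saturated ensemble]\label{saturated}
There is a reachable ensemble $\G(n,m)$ with $m\ge\Lambda$ and the following
properties. Here $\E^+$ refers to either $\G(n+1,m-d)$ or $\G(n+1,m-K+1)$.
\begin{enumerate}
\item[(i)] If $f\le\Theta(\zeta_1)$ is a Harnack function of $s\le\Lambda/2$
variables, then $(\E^+-\E)[Wf(\Gamma_1,\dots,\Gamma_s)]$ is negligible. In
particular, $\E^+F-\E F$ is negligible.
\item[(ii)] For each $j\ne1$, outside a negligible event,
$|V(x_j)|\le\Lambda^{10}$ and $|G_{ij}|^2\le\Lambda^{-800}Y_i$ for all
$i\ne j$.
\end{enumerate}
\end{lemma}
\begin{proof}
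Start from $\G(N-1,d)$ and cut edges until there are at least $\Lambda$ ports.
Then move to a successor whenever this multiplies the mean of $F$ by more than
$1+1/\Lambda$. Since $\sqrt\eta\,e^{-k}\le F\le1$, the procedure stops after
$O(\Lambda\log^{30}N)$ moves, at an ensemble $\G^-$. Let $\G(n,m)$ be its
successor without a new vertex. The two ensembles of $\E^+$ are its other
successors.

Couple $\G^-$ with any successor, and let $\mathcal E$ be the good event of
Lemma~\ref{surgery}. On $\mathcal E$, both $F$ and $Wf$ change by factors
$1+O(N^{-c})$. The old weight of $\mathcal E^c$ is at most
$C\Lambda^{-10}\E^-F+e^{-\sqrt N}$. Hence the new weight of $\mathcal E$ is at
least $\E^-F$, up to an error $O(N^{-c}\E^-F+m/N)$. The stopping rule bounds
the total new weight by $(1+1/\Lambda)\E^-F+O(m/N)$. So the four means of $F$
agree up to negligible errors, and $\mathcal E^c$ is negligible for the new
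weight as well. As $Wf\le F$, this proves (i).

It also proves (ii) when $j$ is new and $i$ ranges over the old ports. Under
the weight $F$, the ports $2,\dots,m$ are exchangeable. The $2d-1$ omitted
ports may therefore be any ports other than $1$ and $j$. Two disjoint choices
give (ii).
\end{proof}

The same conclusions hold in this ensemble when $\Theta$, $W$ and $F$ are all
replaced by $1$, since the stopping condition is then automatic. We call this
the \emph{unweighted} case. It is included in Lemma~\ref{incoherence} and
Proposition~\ref{recursion}(a).

\section{Resonances remove the effect of loops}\label{loops}
Call two distinct ports \emph{coherent} if $|G_{ij}|^2>\Lambda^{-8}Y_iY_j$.
Lemma~\ref{saturated}(ii) does not exclude this, because its bound lacks the
small factor $Y_j$.

\begin{lemma}[Incoherence]\label{incoherence}
In the saturated ensemble, coherence of two given ports is a negligible event.
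\end{lemma}
\begin{proof}
Call a port $j$ \emph{tame} if $|\Gamma_j|\le t_0$ and
$|V(x_j)|\le\Lambda^{10}$.

First we treat sums over ports. Fix a set $J$ of $d$ ports with $1\notin J$,
and use the notation of \eqref{schur}. Put $S=\im\Delta$ and
$\xi=\max_{i\notin J}|g_i|^2/Y_i$. Neither depends on the new potential $V$.
Let $\mathcal B$ be the event that every $j\in J$ is tame and satisfies
Lemma~\ref{saturated}(ii), and that
\[
 h:=\Lambda^{40}\xi>S .
\]
On $\mathcal B$ we have $h=o(1)$ and
$|\sum_{j,l\in J}G_{jl}|\le dt_0+o(1)$. By \eqref{H}, the event
$h\le\re\Delta\le2h$ has conditional probability at least $h/A$. When it
occurs, $h\le|\Delta|\le3h$, and \eqref{schur} gives
$|\Gamma_i^+-\Gamma_i|\le\Lambda^{-40}Y_i$ for all $i\notin J$. Consequently
$F^+\ge F/2$ and
\[
 \sum_{i\notin J}\frac{|G^+(x_i,o)|^2}{Y_i^+}\ge\frac{c\,\xi}{h^2}
 =\frac{c\Lambda^{-40}}h .
\]
In $\G(n+1,m-d)$ the vertices are exchangeable, and $F$ does not depend on
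their labels. The Ward identity therefore gives
\[
 c\Lambda^{-40}\,\E[F;\mathcal B]
 \le\E^+\Bigl[F\sum_i\frac{|G(x_i,o)|^2}{Y_i}\Bigr]
 \le\frac m{(n+1)\eta}\,\E^+F\le C\Lambda^{-998}\M .
\]
So $\mathcal B$ is negligible. For tame ports, \eqref{floor} gives
$S\le C\Lambda^{20}\max_{j\in J}Y_j$. Thus, outside a negligible event, if all
ports of $J$ are tame then
\begin{equation}\label{sums}
 \Bigl|\sum_{j\in J}G_{ij}\Bigr|^2\le C\Lambda^{-20}Y_i\max_{j\in J}Y_j
 \qquad(i\notin J).
\end{equation}

Second, we pass to a single tame port. Fix $i$ and a set $R$ of
$\lfloor N^{c'}\rfloor$ ports avoiding $1$ and $i$. If $c'$ is small, a union
bound shows that, outside a negligible event, \eqref{sums} holds for all tame
$d$-subsets of $R$. Consider $d+1$ tame ports in $R$. Each of the
corresponding entries $G_{ij}$ is a fixed linear combination of their $d$-term
sums. The port with the largest $Y_j$ therefore satisfies
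$|G_{ij}|^2\le\Lambda^{-10}Y_iY_j$. So at most $d$ tame ports of $R$ violate
this inequality. By exchangeability, the event
\begin{equation}\label{tame}
 \{j\text{ is tame},\ |G_{ij}|^2>\Lambda^{-10}Y_iY_j\}
\end{equation}
is negligible for each $j\notin\{1,i\}$.

Finally we remove tameness. Coherence is symmetric, so assume $j\ne1$. Suppose
that $i$ and $j$ are coherent and that $j$ satisfies
Lemma~\ref{saturated}(ii). Resample $V(x_j)$. By \eqref{weak}, the port
becomes tame with conditional probability at least $c$. In that case
\eqref{rankone} gives $|\Gamma_l'-\Gamma_l|\le\Lambda^{-700}Y_l$ for all
$l\ne j$. Hence $F'\ge F/2$. Since $|G_{ij}|^2/Y_j$ is unchanged, the new
configuration belongs to \eqref{tame}. Resampling preserves the law, which
proves the lemma.
\end{proof}

Let $V$ be a fresh potential. Put $\Delta_1=-1/\Gamma_1$ and
$\widehat\Delta=z-V+\Gamma_1+\dots+\Gamma_K$.

\begin{proposition}[The weighted tree recursion]\label{recursion}
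The following statements hold in the saturated ensemble. In (b) and (c),
$\Psi$ is a Harnack function with $\Psi\le N^{o(1)}e^{-r/2}$.
\begin{enumerate}
\item[(a)] Let $f$ and $s$ be as in Lemma~\ref{saturated}(i), and let
$2\le i\le s$. Replacing the argument $\Gamma_i$ of $f$ by
$-1/(z-V+\Gamma_{s+1}+\dots+\Gamma_{s+K})$ changes $\E[Wf]$ by
$O(sN^{-c}\M)$.
\item[(b)] Up to a negligible error,
$\E[W\Psi(\Delta_1)]\ge\E[W\Psi(\widehat\Delta)]$. If $k=0$, the reverse
inequality also holds up to a negligible error.
\item[(c)] Up to a negligible error, uniformly in $M\le\infty$,
\[
 \E\Bigl[W\int_{|u|\le M}\Psi(\Gamma_1+u)\,
 \cc_{\widehat\Delta-\Gamma_1}(u)\,du\Bigr]=\E[WP_M\Psi(\Delta_1)].
\]
\item[(d)] $\M\le C\log N\;\E[We^{-r(\Delta_1)/2}]+C\sqrt\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Join a new vertex to a set $J$ of $K$ ports. Let $\mathcal E$ be the event
that no two ports of $J$ are coherent, and that at most a proportion $N^{-c}$
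of all ports are coherent with a member of $J$. For small $c$, its complement
is negligible by Lemma~\ref{incoherence} and Markov's inequality. On
$\mathcal E$, for every value of $V$,
\[
 \dist\Bigl(\Delta,\ z-V+\sum_{j\in J}\Gamma_j\Bigr)\le C\Lambda^{-4}.
\]
Moreover, if $i\notin J$ is coherent with no member of $J$, then
$|\Gamma_i^+-\Gamma_i|\le|g_i|^2/\im\Delta\le C\Lambda^{-8}Y_i$. Thus
$W^+=(1+O(N^{-c}))W$ on $\mathcal E$.

For (a), take $J=\{s+1,\dots,s+K\}$. By Lemma~\ref{saturated}(i) and
exchangeability, $\E[Wf]$ may be computed in the enlarged graph, with the new
port as the $i$th argument. Shrink $\mathcal E$ by requiring that none of the
first $s$ ports be coherent with a member of $J$. On this event the two
integrands agree within a factor $1+O(N^{-c})$, and so do $F$ and $F^+$. Off
it they are bounded by $F$ and $F^+$, respectively. We have
$\E[F;\mathcal E^c]=O(sN^{-c}\M)$. The same bound follows for $F^+$ by
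subtraction, because $\E^+F-\E F$ is negligible.

For (b), take $J=\{1,\dots,K\}$. Since
$\Psi(-1/\zeta)\le N^{o(1)}\Theta(\zeta)$, Lemma~\ref{saturated}(i) and
exchangeability show that $\E[W\Psi(\Delta_1)]-\E[W^+\Psi(\Delta)]$ is
negligible. Positivity of $\im G$ gives
\[
 \Psi(\Delta)+\Psi(\widehat\Delta)\le N^{o(1)}\sum_{j\in J}\Theta(\Gamma_j).
\]
The event $\mathcal E$ is symmetric in the ports of $J$, so
$\E[W(\Psi(\Delta)+\Psi(\widehat\Delta));\mathcal E^c]$ is negligible.
Restricting to $\mathcal E$ gives the first inequality. When $k=0$ we have
$W^+=W=1$, and the reverse inequality follows as well.

For (c), the integral averaged over $V$ is a Harnack function of
$\Gamma_1,\dots,\Gamma_K$, bounded by $N^{o(1)}\Theta(\Gamma_1)$. Apply (a)
repeatedly, until each of $\Gamma_2,\dots,\Gamma_K$ has been replaced by a
tree recursion of depth $n_1$ whose leaves are ports. The total error is
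$O(K^{2n_1}N^{-c}\M)$. Condition on the graph and average over the fresh
potentials. By \eqref{rules}, the Cauchy density becomes the density of a sum
of $K-1$ real recursions and one potential term. These recursions have
independent leaves with laws $\cc_{\Gamma_u}$, and every potential is
perturbed by an independent variable of law $\cc_{i\eta}$. By
Lemma~\ref{mixing}, the resulting density is within
$Ce^{-cn_1}+CK^{n_1}\sqrt\eta$ of $p$ in $L^1$. Choose
$n_1=\lfloor c'\log N\rfloor$ with $c'$ small.

For (d), Lemma~\ref{incoherence} and \eqref{rankone} show that, outside a
negligible event, $W$ varies by a factor at most two as $V(x_1)$ ranges over
$\R$. This last property does not depend on $V(x_1)$. It is therefore enough
to prove, for the average over $V(x_1)$ alone, that
\[
 \E\min\{1,Y_1\}^{1/2}\le C\log N\;\E e^{-r(\Delta_1)/2}.
\]
Write $\Delta_1=x-V(x_1)+iS$, where $S\ge\eta$. On $\{|\Delta_1|\ge1\}$ we
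have $Y_1\le Ce^{-r(\Delta_1)}$. The event $\{|\Delta_1|<1\}$ requires $S<1$
and contributes at most $C\sqrt S\br x^{-2}\log(2/S)$. For $S<1$ we also have
$\E e^{-r(\Delta_1)/2}\ge c\sqrt S\br x^{-1}$. This proves (d).
\end{proof}

\section{The corridor fixes the imaginary part}\label{bounds}
Put $\alpha_a=\min\{a,\alpha\}$. We show that, in $\G(N-1,d)$,
\begin{equation}\label{portlaw}
 -\log Y_1/\log N\longrightarrow\alpha_a\quad\text{in probability}.
\end{equation}
By \eqref{transferback}, any reachable ensemble may be used. By \eqref{weak}
and \eqref{floor}, the variables in \eqref{portlaw} are tight, and every limit
law is supported in $[0,a]$. Multiplicative constants in this section may
depend on $\eps$. The exponents of negligible errors do not.

\subsection{A narrow corridor gives the upper bound}
We may assume $\alpha_a>0$. Use the saturated ensemble with $k=0$, and take
$\Psi$ from Lemma~\ref{profile}(i) with $L=(1-2\eps)\alpha_a\log N$. Apply
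Lemma~\ref{sibling} to $\widehat\Delta$, with $\zeta_0=z-V$. By \eqref{size},
$J_0\le CL\sqrt\eta$. Proposition~\ref{recursion}(b),(c) and exchangeability
give
\[
 \E\Psi(\Delta_1)\le K\,\E P_\infty\Psi(\Delta_1)+CL\sqrt\eta+O(N^{-c}\M).
\]
The contraction of the profile yields
\[
 \E\Psi(\Delta_1)\le CL^3\bigl(e^{-(1/2-3\eps)L}+\sqrt\eta+N^{-c}\M\bigr).
\]
Insert this into Proposition~\ref{recursion}(d), using \eqref{size}, and
absorb the term containing $\M$. We obtain
$\E\Theta(\Gamma_1)\le N^{-\alpha_a/2+O(\eps)}$. Since $\eps$ is arbitrary,
Markov's inequality shows that every limit law is supported in
$[\alpha_a,a]$.

\subsection{A wide corridor gives the lower bound}
Pass to a subsequence with a limit law, and let $\alpha_*$ be the maximum of
its support. Suppose that $\alpha_*>\alpha_a$. Then $\alpha<\alpha_*\le a$.
For small $\eps>0$ put
\[
 b=N^{-\alpha_*+2\eps},\qquad L=\frac{\log(1/b)}{1+\eps},\qquad
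 M=L^{10},\qquad k=(\log N)^{30}.
\]
Then $L\ge(1+\eps)\ell$ for large $N$. Work in the saturated ensemble for
these $b$ and $k$, and take $\Psi$ from Lemma~\ref{profile}(ii).

We first show that
\begin{equation}\label{Wlarge}
 \liminf_{N\to\infty}\PP(W\ge e^{-1})>0 .
\end{equation}
Let $u(s,t)=\E[t/(t+Y_1+\dots+Y_s)]$. The integrand is a Harnack function
bounded by one. Apply the unweighted case of Proposition~\ref{recursion}(a) to
each of its arguments; an unused first variable removes the restriction
$i\ge2$. Put $B=\exp\sqrt{\log N}$. The denominator of each recursion step
exceeds $B$ in modulus with probability at most $C/B$. Otherwise the output
has imaginary part at least $B^{-2}$ times the sum of those of the inputs.
Hence
\[
 u(s,t)\le u(Ks,B^2t)+Cs/B+Cs^2N^{-c}.
\]
Start from $s=1$ and $t=N^{-\alpha_*+\eps}$. Here $u$ is bounded away from
zero, by the definition of $\alpha_*$. Iterate until $k^2\le s\le Kk^2$. This
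takes $O(\log\log N)$ steps, so the final $t$ is at most $b$ and the errors
sum to $o(1)$. Thus $u(s,b)$ is bounded away from zero.

Given the unordered values of the $\Gamma_i$, the sum
$\sum_{i\le s}y_b(\Gamma_i)$ is a sample without replacement, with mean $sq$
and variance at most $sq$. If $q>1/k$, it exceeds $k/2$ with conditional
probability at least $1-4/k$. Since $y_b(\Gamma_i)\le Y_i/b$, we get
$u(s,b)\le\PP(q\le1/k)+o(1)$. This proves \eqref{Wlarge}.

With probability $1-o(1)$, both $Y_1\ge N^{-\alpha_*-\eps}$ and
$|\Gamma_1|\le\log N$ hold. By \eqref{Wlarge} and \eqref{size},
\begin{equation}\label{masslower}
 \E[W\Psi(\Delta_1)]\ge N^{-\alpha_*/2-O(\eps)}.
\end{equation}

We now bound the same expectation from above. The function $\psi$ is supported
in $\{\im w\ge b\}$. Apply the lower bound of Lemma~\ref{sibling} to
$\widehat\Delta$, and restrict each integral $J_j$ to $|u|\le M$. After
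averaging over $V$, its Cauchy density is at most
$\|\rho\|_\infty\le CM^2p(u)$ on that range. Proposition~\ref{recursion}(b),(c)
give
\[
 \E[W\Psi(\Delta_1)]\ge K\,\E[WP_M\Psi(\Delta_1)]
 -CM^2\,\E[WP_M\Psi(\Delta_1)y_b(\Gamma_2)]-O(N^{-c}\M).
\]
By exchangeability, replacing $y_b(\Gamma_2)$ by $2q$ can only increase the
second expectation on the right. If $q>2k^{-1}\log N$, then $W\le N^{-2}$,
which gives a negligible contribution. Since $M^2k^{-1}\log N=o(L^{-2})$, the
expansion of the profile yields
\[
 \E[W\Psi(\Delta_1)]\ge(1+cL^{-2})\,\E[W\Psi(\Delta_1)]-O(N^{-c}\M).
\]
Therefore $\E[W\Psi(\Delta_1)]\le N^{-c_0}\M$ for large $N$, with $c_0>0$
independent of $\eps$. Proposition~\ref{recursion}(d) and \eqref{size} now
give $\M\le N^{-\alpha_*/2+O(\eps)}$. Thus
\[
 \E[W\Psi(\Delta_1)]\le N^{-\alpha_*/2-c_0+O(\eps)} .
\]
For small $\eps$ this contradicts \eqref{masslower}, and \eqref{portlaw} is
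proved.

\section{From ports to eigenvectors}\label{vectors}
\begin{proof}[Proof of Theorem~\ref{ldos}]
The configuration model $\G(N,0)$ is simple with probability bounded below,
and is uniform on that event \cite{Bollobas}. It therefore suffices to work in
this model. Conditionally on $o$ having no loop, deleting $o$ leaves
$\G(N-1,d)$. By the unweighted case of Lemma~\ref{incoherence} and by
\eqref{transferback}, with probability $1-o(1)$,
\begin{equation}\label{finalinc}
 |G_{ij}|=o(1)\sqrt{Y_iY_j}\qquad(1\le i<j\le d).
\end{equation}
Write $G(o,o)=-1/\Delta$ as in \eqref{schur}. Then \eqref{portlaw} gives
\begin{equation}\label{self}
 S:=\im\Delta=\eta+(1+o(1))\sum_{i\le d}Y_i=N^{-\alpha_a+o(1)}
\end{equation}
in probability. By \eqref{weak}, both $|\Delta|$ and $1/|\Delta|$ are tight.
The theorem follows from $\im G(o,o)=S/|\Delta|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
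Work in the simple graph and fix $a\in(\tau,1)$. Every sequence of energies in
$I$ satisfies \eqref{H} with $2A$ in place of $A$, and has the same limit
$\alpha$. So \eqref{finalinc} and \eqref{self} hold uniformly over such
energies. We use the Wegner and Minami estimates \cite{AWbook}: the number $Z$
of eigenvalues in an interval of length $h$ satisfies $\E Z\le CNh$ and
$\E[Z(Z-1)]\le(CNh)^2$.

We begin with the eigenvalue count. Resample the potentials at the $d$
neighbors of $o$, one at a time. At step $j$, the event $|\Gamma_j|\le t_0$
has conditional probability at least $c$. Each intermediate configuration
satisfies \eqref{finalinc} with probability $1-o(1)$. By \eqref{rankone},
step $j$ then moves the other $\Gamma_i$ by $o(Y_i)$. Hence
$|\sum_{i,j}G_{ij}|\le dt_0+o(1)$ with probability at least $c^d-o(1)$.
Averaging over $V(o)$ and using \eqref{H} gives $\E\im G(o,o)\ge c$.
Integrate $\E\im\operatorname{Tr}G$ over the middle half of $I$. Eigenvalues
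outside $I$ contribute $O(N\eta)=o(N|I|)$ by the Wegner estimate. So the
expected count in $I$ is of order $N|I|$.

Next fix $E'\in I$, take $z=E'+i\eta$, and let
\[
 \mathcal R=\{x:\ N^{\alpha_a-\eps}\le\im G(x,x)\le N^{\alpha_a+\eps}\}.
\]
Condition on everything except $V(o)$. The conditional mean of $\im G(o,o)$ is
bounded. If $|\alpha_a+\log S/\log N|\le\eps/2$, then $o\notin\mathcal R$
forces $|\re\Delta|\ge\frac12N^{\eps/4}S$, and these values contribute
$O(N^{-\eps/4})$ to that mean. By \eqref{self},
\[
 \E[\im G(o,o);\ o\notin\mathcal R]=o(1).
\]

Consider the eigenvectors with $|E_j-E'|\le\eta$. They satisfy
$\sum_j\varphi_j(x)^2\le2\eta\im G(x,x)$. Their total mass outside
$\mathcal R$ therefore has expectation $o(N\eta)$, and on $\mathcal R$ each
squared entry is at most $2N^{\alpha_a-a+\eps}$. Also
$\E|\mathcal R|\le CN^{1-\alpha_a+\eps}$, so
$|\mathcal R|\le N^{1-\alpha_a+2\eps}$ with probability $1-o(1)$. By the
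Minami estimate and Cauchy--Schwarz, the exceptional event accounts for an
expected number $o(N\eta)$ of these eigenvectors. Outside it, the squared
entries in $\mathcal R$ that are smaller than $N^{\alpha_a-1-3\eps}$ carry
mass at most $N^{-\eps}$ in each eigenvector.

The expected total mass on squared entries outside
\[
 [N^{\alpha_a-1-3\eps},\ 2N^{\alpha_a-a+\eps}]
\]
is thus $o(N\eta)$, uniformly in $E'$. Cover $I$ by $O(|I|/\eta)$ such
windows. Both exponents tend to $-D$ as $a\uparrow1$ and $\eps\downarrow0$,
which proves the theorem.
\end{proof}

\section{Scope and open questions}
The results identify exponents. Dimension zero means localization on
$N^{o(1)}$ vertices; we have not shown that a bounded number of vertices
suffices. Theorem~\ref{main} describes almost all of an eigenvector's mass. It
bounds the inverse participation ratio $\sum_x\varphi_j(x)^4$ of a typical
eigenvector below by $N^{-D-o(1)}$. A matching upper bound would require
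control of the exceptional entries.

Poisson level statistics are predicted for $N\ll N_\xi$, and Wigner--Dyson
statistics for $N\gg N_\xi$ \cite{TMS}. Our estimates lose powers of $N\eta$
and do not reach the level spacing.

The formula of Corollary~\ref{cauchy} holds along any family satisfying
\eqref{H} in which $\sigma$ is continuous and $\log(K\lambda)$ crosses zero
with nonzero derivative. We have verified this crossing only for Cauchy
disorder at $E=0$. Theorems~\ref{main} and~\ref{ldos} do not need it. Uniform
disorder near the ends of its support, and potentials without a density, fall
outside \eqref{H}.

\appendix
\section{A simple crossing for Cauchy disorder}
\begin{proof}[Proof of Corollary~\ref{cauchy}]
By \eqref{rules}, $\nu=\cc_{i\mu}$, where $\mu>0$ solves $1/\mu=\gamma+K\mu$.
Then $p=\cc_{is}$ with $s=1/\mu-\mu$, and $ds/d\gamma>0$. At $\beta=1/2$,
write $\Lop=JQ$ with $Jf(y)=f(1/y)/|y|$. The operator $J$ is a self-adjoint
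unitary on $L^2(\R)$. The positive eigenfunction $f$ lies in $L^2$ and is even
by simplicity. Differentiate $\lambda Jf=Qf$ in $s$ and pair with $f$. This
gives
\[
 \partial_s\log\lambda
 =-\frac{\int|t|e^{-s|t|}|\widehat f(t)|^2\,dt}
        {\int e^{-s|t|}|\widehat f(t)|^2\,dt}<0 .
\]

Let $(X_j)$ be the stationary chain $X_{j+1}=1/(U_j-X_j)$, where the $U_j$ are
independent with density $p$. Since $\E\log|X_j|=\log\mu$, Jensen's inequality
gives
\[
 C\lambda^n\ge\int\br y^{-1}\Lop^n\nu(y)\,dy
 =\E\Bigl[\br{X_n}^{-1}\prod_{j=1}^n|X_j|\Bigr]\ge c\mu^n .
\]
Thus $K\lambda\ge K\mu$, and $K\mu\to\sqrt K>1$ as $\gamma\downarrow0$.

With $\chi=\ind_{[-1,1]}$ we have $J=\chi J+J\chi$. Hence, in operator norm on
$L^2$,
\[
 \lambda^2\le\|QJQ\|\le2\|Q\chi\|\le2\sqrt2\,\|p\|_2\longrightarrow0
 \qquad(\gamma\to\infty).
\]
So $K\lambda=1$ at exactly one point $\gamma_c$, where
$\kappa=-\partial_\gamma\log\lambda>0$. Put
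$x_c=\pi^2\sigma(\gamma_c)^2/(2\kappa)$. For $\gamma=\gamma_c-x/\log^2N$, the
limit \eqref{alpha} is $\sqrt{x_c/x}$ when $x>0$, and is infinite otherwise.
Apply Theorem~\ref{main}.
\end{proof}

\end{document}
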